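\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\p}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Absence of short gaps between zeta zeros implies the Alternative Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Assume the Riemann Hypothesis. The known correlations of the zeta zeros cannot force gaps shorter than half the mean spacing, because they are compatible with the Alternative Hypothesis, under which the normalized gaps approach $\frac12,1,\frac32,\ldots$ We prove that this is the only obstruction. If for every $\varepsilon>0$ almost no normalized gap is below $\frac12-\varepsilon$, then almost all normalized gaps approach positive multiples of $\frac12$. It follows that a positive proportion of the gaps are below $\frac12+\varepsilon$, and that the pair correlation conjecture on any range of frequencies beyond Montgomery's gives a positive proportion below some constant less than $\frac12$. These results come from a rigidity theorem for stationary point processes.
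\end{abstract}

\section{Zeta zeros and the Alternative Hypothesis}

Let $0<\gamma_1\leq\gamma_2\leq\cdots$ be the positive ordinates of the zeros of the Riemann zeta function, repeated according to multiplicity. The number of them up to height $T$ is $N(T)\sim T\log T/2\pi$. We assume the Riemann Hypothesis (RH) whenever these zeros are discussed. The normalized gaps and their empirical law are
\[
d_k=(\gamma_{k+1}-\gamma_k)\frac{\log\gamma_k}{2\pi}
\qquad\text{and}\qquad
\nu_T=\frac1{N(T)}\sum_{k\leq N(T)}\delta_{d_k}.
\]
Small gaps are commonly measured by the two constants
\[
\mu=\liminf_{k\to\infty}d_k
\qquad\text{and}\qquad
\mu_D=\inf\Big\{\lambda:\liminf_{T\to\infty}\nu_T([0,\lambda])>0\Big\}.
\]
Clearly $\mu\leq\mu_D$, and both are conjectured to vanish.

The subject begins with Montgomery's theorem on pair correlation \cite{Mon}. Upper bounds for $\mu$ slightly above $\frac12$ were obtained in \cite{MO}, \cite{CGG} and a series of later papers including \cite{Ino}. Very recently Bondarenko and Heap \cite{BH} proved that $\mu\leq\frac12$. For positive proportions, refinements of Montgomery's argument in \cite{CCLM}, \cite{CGL} and \cite{BGMM} give $\mu_D\leq0.6039$, which is the best bound under RH known to us; see also \cite{Lam} for recent work on the distribution of small gaps. The value $\frac12$ has an arithmetic meaning. Conrey and Iwaniec \cite{CI} showed that sufficiently many gaps below it would give strong lower bounds for class numbers of imaginary quadratic fields.

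The standard explanation of why $\frac12$ is hard to pass is the \emph{Alternative Hypothesis}; see \cite{FGL}, \cite{Bal} and \cite{LR1}. We use the form of it which allows an exceptional set of density zero:
\begin{equation}\label{AH}
\nu_T\big(\big\{d:\operatorname{dist}(d,\{\tfrac12,1,\tfrac32,\ldots\})>\varepsilon\big\}\big)\to0
\quad\text{for every }\varepsilon>0.
\end{equation}
Lagarias and Rodgers \cite{LR1} and Tao \cite{Tao} showed that this is compatible with the correlations of all orders computed by Montgomery \cite{Mon}, Hejhal \cite{Hej} and Rudnick and Sarnak \cite{RS}. Those correlations therefore cannot exclude the seemingly much weaker statement
\begin{equation}\label{noshort}
\nu_T([0,\tfrac12-\varepsilon])\to0\quad\text{for every }\varepsilon>0.
\end{equation}
This leaves two problems. The first is to bring the bound for $\mu_D$ down to the barrier $\frac12$. The second is to describe all the ways in which the zeros could stay above the barrier, and in particular to decide whether there are any besides (\ref{AH}).

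In this paper we show that (\ref{noshort}) and (\ref{AH}) are equivalent, and deduce that $\mu_D\leq\frac12$. The precise statements are Theorem \ref{zeta} and its corollaries in Section \ref{consequences}. They follow from Theorem \ref{rigid}, which says that a stationary point process having the Rudnick--Sarnak correlations and no gap below $\frac12$ lies in a translate of $\frac12\Z$.

The proof is by factorization. We construct an entire function $\Lambda$ with spectrum in $[0,1]$ which vanishes at the points of the process. A complementary factor $H$ is obtained by discarding the frequencies above $1$ from a regularized version of $1/\Lambda$. At the critical separation the product $\Lambda H$ turns out to be asymptotically $\frac12$-periodic. As its spectrum lies in $[0,2]$, it must behave like $1+be^{4\pi iz}$, whose zeros form a lattice.

Two ingredients are due to Bondarenko and Heap \cite{BH}, whose work is the closest to ours. They take the Cayley transform of a quotient of shifted zeta functions and test it against a M\"obius resonator. Our quotient $\Lambda(z+\frac12)/\Lambda(z)$ and our factor $H$ are the local counterparts of these objects. What we add is the analysis of the case of equality, and the passage from the rare configurations which carry the mass of the resonator to almost all configurations.

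Throughout, $e(x)=e^{2\pi ix}$ and $\hat g(\xi)=\int g(x)e(-\xi x)dx$. The \emph{spectrum} of a tempered function is the support of its Fourier transform.

\section{Mock-Gaussian point processes}

In this section we recall the only arithmetic input of the paper and express it in terms of point processes. For a point process $X$ on $\R$ write $X(g)=\sum_{x\in X}g(x)$, with multiplicities. For Schwartz functions $g_1,\ldots,g_n$ put
\[
\mathcal G(g_1,\ldots,g_n)=\sum\ \prod_{\{i\}}\hat g_i(0)\prod_{\{i,j\}}\int_\R|\xi|\,\hat g_i(\xi)\hat g_j(-\xi)\,d\xi ,
\]
where the sum is over the partitions of $\{1,\ldots,n\}$ into singletons $\{i\}$ and pairs $\{i,j\}$. These are the moments of a Gaussian field. The following terminology comes from Hughes and Rudnick \cite{HR}.

\begin{definition}
Let $0<\theta\leq1$. A stationary point process $X$, whose counts in bounded intervals have finite moments of all orders, is \emph{mock-Gaussian up to $\theta$} if for every $n\geq1$
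\begin{equation}\label{mock}
\E\prod_{i=1}^nX(g_i)=\mathcal G(g_1,\ldots,g_n)
\end{equation}
whenever the $g_i$ are Schwartz functions with spectra in $[-\alpha_i,\alpha_i]$ and $\alpha_1+\cdots+\alpha_n<2\theta$.
\end{definition}

For given $T$ put $x_k=\gamma_k\log T/2\pi$ and $L_T=T\log T/2\pi$. The next result is Theorem 3.2 of Rudnick and Sarnak \cite{RS}, with the main term written out as in their Theorem 3.1, for the test function $\int\prod_ig_i(y_i-t)dt$. Section 4 of \cite{RS} converts it into the more familiar statement involving sine kernel determinants.

\begin{theorem}[Rudnick--Sarnak]\label{RSthm}
Assume RH. If $g_1,\ldots,g_n$ are Schwartz functions with spectra in $[-\alpha_i,\alpha_i]$ and $\sum_i\alpha_i<2$, then
\[
\lim_{T\to\infty}\frac1{L_T}\int_\R\prod_{i=1}^n\Big(\sum_{k\leq N(T)}g_i(x_k-t)\Big)dt=\mathcal G(g_1,\ldots,g_n).
\]
\end{theorem}

Let $X_T$ be the process with points $x_k-\tau$, $k\leq N(T)$, where $\tau$ is uniform on $[0,L_T]$. The following compactness statement is standard; compare \cite{AR}.

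\begin{lemma}\label{limit}
Assume RH. Every sequence $T\to\infty$ has a subsequence along which $X_T$ converges in law to a process $X$ that is mock-Gaussian up to $1$. Along this subsequence, for continuous and rapidly decreasing $h$ on $\R^n$,
\begin{equation}\label{corr}
\frac1{N(T)}\sum_{k_0,\ldots,k_n}h(x_{k_1}-x_{k_0},\ldots,x_{k_n}-x_{k_0})\to
\E\sum_{y_0,\ldots,y_n}h(y_1-y_0,\ldots,y_n-y_0).
\end{equation}
Here the first sum is over distinct indices up to $N(T)$, and the second is over distinctly labelled points of $X$ with $y_0\in[0,1)$.
\end{lemma}

\begin{proof}
Apply Theorem \ref{RSthm} with every $g_i$ equal to a majorant of $\mathbf 1_{[0,1]}$ having a sufficiently narrow spectrum. This bounds $\E X_T([s,s+1])^n$ uniformly in $s\in\R$ and large $T$. Hence the laws of $X_T$ are tight, and sums of rapidly decreasing functions over tuples of points are uniformly integrable, with uniformly small tails. A translation by $s$ changes the law of $X_T$ by $O(|s|/L_T)$ in total variation, so every limit is stationary.

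A unit interval contains $O(\log T)$ of the $x_k$. The values $t\notin[0,L_T]$ therefore contribute $O((\log T)^n)$ to the integral in Theorem \ref{RSthm}, and (\ref{mock}) follows. In the same way (\ref{corr}) follows from the test function $g(y_0)h(y_1-y_0,\ldots,y_n-y_0)$, where $g$ is continuous, compactly supported and of integral one.
\end{proof}

Call a point process \emph{$c$-separated} if it is simple and its points are almost surely at mutual distances at least $c$. Until the end of Section \ref{critical} we fix $\theta\in(0,1]$ and assume that
\begin{equation}\label{standing}
X\text{ is mock-Gaussian up to $\theta$ and $c$-separated, where }c=\frac1{1+\theta}.
\end{equation}
We also fix a smooth $\psi:\R\to[0,1]$ which equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$, and write $\psi_\delta(\xi)=\psi(\xi/\delta)$ for $0<\delta\leq1$. Constants may depend on $\theta$ and $\psi$. They are deterministic unless written $C_X$.

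\section{Spectral truncation and a convolution identity}

We realize $X$ on the space of $c$-separated subsets of $\R$, and write $\langle A,B\rangle=\E A\overline B$ and $\|A\|$ for the inner product and norm of $L^2(\p)$. The translations $(S_tA)(X)=A(X-t)$ form a strongly continuous unitary group, so that $S_t=\int e(\xi t)\Pi(d\xi)$ by Stone's theorem. The spectrum of $A\in L^2(\p)$ is the support of the measure $\langle\Pi(\cdot)A,A\rangle$. We need two standard facts about spectral subspaces (cf.\ \cite{Arv}).
\begin{enumerate}
\item[(S1)] The spectrum of $A$ lies in a given closed set if and only if the spectrum of almost every path $t\mapsto S_tA$ does.
\item[(S2)] If $A$ is bounded with spectrum in $[a,\infty)$ and $B\in L^2(\p)$ has spectrum in $[b,\infty)$, then $AB$ has spectrum in $[a+b,\infty)$.
\end{enumerate}
The paths are tempered because $\E\int|S_tA|(1+t^2)^{-1}dt<\infty$, and (S1) follows from $\int k(t)S_tA\,dt=\int\hat k(-\xi)\Pi(d\xi)A$. For (S2), smooth $A$ along the flow so that its spectrum is compact, argue path by path, and remove the smoothing.

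The truncation we shall use is the orthogonal projection
\[
P=\Pi((-\infty,\theta)).
\]
Its kernel consists of the variables with spectrum in $[\theta,\infty)$.

Let $\mathcal A$ be the class of Schwartz functions supported in $[\eta,\infty)$ for some $\eta>0$. For $a\in\mathcal A$ we define the linear statistic with \emph{symbol} $a$ by
\[
Z_a=\sum_{x\in X}\int_0^\infty a(\xi)e(-\xi x)\frac{d\xi}\xi .
\]
By separation $Z_a$ is bounded. Its spectrum lies in the support of $a$, and $S_tZ_a$ has symbol $a(\xi)e(\xi t)$. In the Gaussian model $\mathcal G$ these variables are centred, two of them have pairing zero, and the pairing of $Z_a$ with $\overline{Z_b}$ is $\int a\bar b\,d\xi/\xi$. For a measure $\lambda$ on $[0,\infty)$ write $\exp_*\lambda=\sum_{n\geq0}\lambda^{*n}/n!$.

\begin{lemma}\label{wick}
For $a,b\in\mathcal A$,
\[
\langle Pe^{Z_a},Pe^{Z_b}\rangle=\exp_*\big(a(\xi)\overline{b(\xi)}\,d\xi/\xi\big)\big([0,\theta)\big).
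\]
\end{lemma}

\begin{proof}
Let $A=Z_{a_1}\cdots Z_{a_m}$ and $B=Z_{b_1}\cdots Z_{b_n}$. Let $\lambda$ be zero if $m\neq n$. If $m=n$, let $\lambda$ be the sum over permutations $\sigma$ of the convolution of the $n$ measures $a_i\overline{b_{\sigma(i)}}\,d\xi/\xi$. Thus $\int e(\xi t)\lambda(d\xi)$ is the Gaussian value of $\langle S_tA,B\rangle$. We claim that $\langle\Pi(\cdot)A,B\rangle=\lambda$ on $(-\infty,\theta']$ for each $\theta'<\theta$.

Choose $\eta>0$ with $(m+n)\eta<\theta-\theta'$. By multilinearity and a partition of unity we may assume that each symbol is supported either in $[\theta,\infty)$ or in an interval of length $\eta$. Suppose that the least points of the supports of the $a_i$ have sum greater than $\theta'$, or that those of the $b_j$ do. Then both measures vanish on $(-\infty,\theta']$, the first by (S2). Otherwise the greatest points of the supports have sum less than $\theta$ for each of the two families. Then (\ref{mock}) applies to $\langle S_tA,B\rangle$ for every $t$, and the two measures coincide. This proves the claim.

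Hence $\langle PZ_a^m,PZ_b^n\rangle$ is zero for $m\ne n$ and equals $n!\,(a\bar b\,d\xi/\xi)^{*n}([0,\theta))$ for $m=n$. The exponential series converge uniformly, and the lemma follows.
\end{proof}

We shall apply this formula to symbols close to $\psi_\delta$. The main terms will be of order $1/\delta$, and it is important that the errors stay bounded. The proof of this uses a smoothed form of the classical convolution identity between the Buchstab and Dickman functions; see \cite[Chapter III.6]{Ten} for these functions.

\begin{lemma}\label{inner}
There is a constant $\kappa>0$ with the following property. Let $s,s'\in[0,1]$, and let $a,b\in\mathcal A$ be bounded by $3$ and satisfy
\[
\int_0^\theta\Big(|a(\xi)-\psi_\delta(\xi)e(s\xi)|+|b(\xi)-\psi_\delta(\xi)e(s'\xi)|\Big)\frac{d\xi}\xi=O(\delta).
\]
Then
\[
\langle Pe^{Z_a},Pe^{Z_b}\rangle=\frac\kappa\delta\int_0^\theta e((s-s')u)\,du+O(1).
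\]
\end{lemma}

\begin{proof}
Put $m_\delta=\exp_*(\psi_\delta^2\,d\xi/\xi)$ and $M(v)=m_1((-\infty,v])$. Let $D$ be the value at time one of a driftless subordinator with L\'evy measure $(1-\psi^2)\,d\xi/\xi$ on $(0,\infty)$, so that $\E D\leq2$. For $q>0$ the product of the Laplace transforms of $m_1$ and of the law of $D$ is
\[
\exp\int_0^\infty\big(e^{-q\xi}-1+\psi(\xi)^2\big)\frac{d\xi}\xi .
\]
Its logarithmic derivative is $-1/q$, so it equals $\kappa/q$ for some $\kappa>0$. The convolution of the two measures is therefore $\kappa$ times Lebesgue measure on $[0,\infty)$. In other words,
\[
\E M(v-D)=\kappa v,\qquad v\geq0.
\]
Since $\p(D\leq4)\geq\frac12$, every unit interval has $m_1$-measure at most $10\kappa$. Thus $0\leq M(v)-M(v-D)\leq10\kappa(D+1)$, and $M(v)=\kappa v+O(1)$. By scaling,
\begin{equation}\label{linear}
m_\delta([0,u])=M(u/\delta)=\kappa u/\delta+O(1),\qquad u\geq0.
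\end{equation}

On $(0,\theta)$ we have $a\bar b\,d\xi/\xi=e((s-s')\xi)\psi_\delta^2\,d\xi/\xi+r$, where $r$ has total variation $O(\delta)$. On $[0,\theta)$ the convolution exponential of this measure is the convolution of $e((s-s')u)m_\delta(du)$ with $\exp_*r$. The last measure differs from the unit mass at zero by $O(\delta)$ in total variation, while $m_\delta([0,\theta))=O(1/\delta)$. By Lemma \ref{wick} the inner product is
\[
\int_{[0,\theta)}e((s-s')u)\,m_\delta(du)+O(1).
\]
It remains to integrate by parts and use (\ref{linear}).
\end{proof}

\section{The entire function of the process}

We now construct an entire function whose zeros are the points of $X$. For the sine process such a function was introduced in \cite{CNN}. Our regularized products are of the kind used for the zeta function in \cite{GHK}. Put
\[
J(z)=\int_0^\infty\psi(v)e(vz)\frac{dv}v\quad(\im z>0),\qquad
K(z)=\int_1^2\psi'(v)e(vz)\,dv\quad(z\in\mathbb C).
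\]
Then $K(0)=1$, and integration by parts gives $J'(z)=-K(z)/z$. It also shows that $K$ and $K'$ decrease rapidly in every half-plane $\im z\geq-y_0$, and that $J(z)=O((1+|z|)^{-2})$ in every half-plane $\im z\geq y_0>0$. For $\im z>0$ define
\[
Y_\delta(z)=\sum_{x\in X}J(\delta(z-x))\qquad\text{and}\qquad R_\delta(z)=\exp Y_\delta(z).
\]
Thus $Y_\delta(z)$ is the linear statistic with symbol $\psi_\delta(\xi)e(\xi z)$, and $S_tY_\delta(z)=Y_\delta(z+t)$. By separation, $Y_1$ is bounded on $\im z\geq y_0$ and
\[
\frac{\partial}{\partial\delta}Y_\delta(z)=-\frac1\delta\sum_{x\in X}K(\delta(z-x))=O(\delta^{-2}).
\]
Consequently
\begin{equation}\label{crude}
|Y_\delta(z)|\leq C(y_0)/\delta,\qquad\im z\geq y_0>0.
\end{equation}
In particular $R_\delta$ is bounded and holomorphic in each such half-plane, so that $R_\delta(z)$ has spectrum in $[0,\infty)$.

The next two lemmas say that ratios of values of $R_\delta$ remain under control as $\delta\to0$, whereas a single value is large with a probability that stays away from zero.

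\begin{lemma}\label{moments}
For $\lambda,y_0>0$ there is a constant $C=C(\lambda,y_0)$ such that
\[
\E\exp\big(\lambda|Y_\delta(z)-Y_\delta(w)|\big)\leq C(2+|z-w|)^C
\]
for all $\delta\in(0,1]$ and all $z,w$ with imaginary parts at least $y_0$.
\end{lemma}

\begin{proof}
Write $Z=Y_\delta(z)-Y_\delta(w)$ and
\[
\sigma^2=\int_0^1\min(2,2\pi\xi|z-w|)^2\frac{d\xi}\xi=O(\log(2+|z-w|)).
\]
Let $p\geq1$ be an integer and put $\eta=\theta/(3p)$. If $\delta\geq\eta$, then $|Z|=O(p)$ by (\ref{crude}). If $\delta<\eta$, then $Z$ differs by $Y_\eta(z)-Y_\eta(w)=O(p)$ from the statistic $Z'$ with symbol $(\psi_\delta-\psi_\eta)(\xi)(e(\xi z)-e(\xi w))$. This symbol is supported in $(0,2\eta]$, and $2p\cdot2\eta<2\theta$. Hence (\ref{mock}) gives $\E|Z'|^{2p}\leq p!\,\sigma^{2p}$. In both cases, with $C_1$ depending only on $y_0$,
\[
\p(|Z|>C_1p)\leq p!\,\sigma^{2p}p^{-2p}\leq\sigma^{2p}/p!.
\]
It follows that
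\[
\E e^{\lambda|Z|}\leq\sum_{p\geq0}e^{\lambda C_1(p+1)}\frac{\sigma^{2p}}{p!}=e^{\lambda C_1}\exp\big(e^{\lambda C_1}\sigma^2\big).\qedhere
\]
\end{proof}

\begin{lemma}\label{large}
Let $\Omega_0$ be a translation invariant event of positive probability. There is $p_0>0$ such that, for all sufficiently small $\delta$,
\[
\p\Big(\Omega_0\cap\big\{\log|R_\delta(i)|\geq p_0\sqrt{\log(1/\delta)}\big\}\Big)\geq p_0.
\]
\end{lemma}

\begin{proof}
Put $N_\delta=\re Y_\delta(i)/\sqrt{\log(1/\delta)}$. Given $n\geq2$, fix $\eta<\theta/n$. The variable $Y_\eta(i)$ is bounded. For $\delta<\eta$, (\ref{mock}) shows that the first $n$ moments of $\re(Y_\delta(i)-Y_\eta(i))$ are those of a centred normal variable of variance
\[
\frac12\int_0^\infty(\psi_\delta-\psi_\eta)^2e^{-4\pi\xi}\frac{d\xi}\xi=\frac12\log\frac1\delta+O_\eta(1).
\]
So $N_\delta$ converges, in law and with all its moments, to a centred normal variable of variance $\frac12$. Hence there is $b>0$ such that $\E[|N_\delta|;\Omega_0]\geq4b$ and $\E N_\delta^2\leq1$ for all small $\delta$.

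The spectrum of $\mathbf 1_{\Omega_0}$ is $\{0\}$, while that of $Y_\delta(i)$ lies in $[\delta,\infty)$. Therefore $\E[N_\delta;\Omega_0]=0$, and so $\E[N_\delta^+;\Omega_0]\geq2b$. By the Cauchy--Schwarz inequality,
\[
b\leq\E[N_\delta;\Omega_0\cap\{N_\delta\geq b\}]\leq\p(\Omega_0\cap\{N_\delta\geq b\})^{1/2}.
\]
We may take $p_0=\min(b,b^2)$.
\end{proof}

The function $Q=e^{-J}$ satisfies $Q'/Q=K(z)/z$. It therefore extends to an entire function whose only zero is a simple one at the origin, and $Q(z)=1+O((1+|z|)^{-2})$ in every horizontal strip. Hence
\[
\Lambda_\delta(z)=\prod_{x\in X}Q(\delta(z-x))
\]
is entire, vanishes exactly on $X$, and equals $1/R_\delta$ in the upper half-plane. From now on, limits as $\delta\to0$ are taken along negative powers of $2$.

\begin{lemma}\label{entire}
Almost surely $\Lambda_\delta(z)/\Lambda_\delta(i)$ converges locally uniformly to an entire function $\Lambda$ with the following properties.
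\begin{enumerate}
\item[(i)] The zero set of $\Lambda$ is $X$.
\item[(ii)] $|\Lambda(z)e^{-i\pi z}|\leq C_X(2+|z|)^Ce^{\pi|\im z|}$. In particular, on every horizontal line $\Lambda$ has polynomial growth and spectrum in $[0,1]$.
\item[(iii)] With $\omega=e^{i\pi(1/2-c)}$, the function
\[
f(z)=\omega\,\frac{\Lambda(z+c)}{\Lambda(z)}
\]
satisfies $\re f(z)\geq0$ and $S_tf(z)=f(z+t)$ for $\im z>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Almost surely $0\notin X$. Put
\[
\ell_\delta(z)=\frac{\Lambda_\delta'(z)}{\Lambda_\delta(z)}=\sum_{x\in X}\frac{K(\delta(z-x))}{z-x}.
\]
By dominated convergence, $\ell_\delta'(z)\to-\sum_x(z-x)^{-2}$ locally uniformly off $X$. The difference $\ell_\delta(0)-\ell_{2\delta}(0)$ is the statistic with symbol $-2\pi i\xi(\psi_\delta-\psi_{2\delta})$, whose norm is $O(\delta)$ by (\ref{mock}). So $\ell_\delta(0)$ converges almost surely. Moreover $\im\ell_\delta(0)=\sum_x\delta q(\delta x)$, where $q(s)=\im K(s)/s$ is an even Schwartz function with spectrum in $[-2,2]$ and integral $\pi$. By (\ref{mock}) this sum has mean $\pi$ and variance $O(\delta^2)$. The limit of $\ell_\delta(0)$ is therefore $\beta+i\pi$ with $\beta$ real.

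It follows that the entire functions
\[
\ell_\delta(z)-\beta-i\pi-\sum_{x\in X}\Big(\frac1{z-x}+\frac1x\Big)
\]
tend to zero locally uniformly. This proves the convergence of $\Lambda_\delta/\Lambda_\delta(i)$ to
\begin{equation}\label{product}
\Lambda(z)=\Lambda(0)\,e^{(\beta+i\pi)z}\prod_{x\in X}\Big(1-\frac zx\Big)e^{z/x},\qquad\Lambda(i)=1,
\end{equation}
and gives (i).

Lemma \ref{moments} and Fatou's lemma show that $\E|\Lambda(z)|\leq C(2+|z|)^C$ for $\im z\geq\frac12$. Thus $|\Lambda(z)|(2+|z|)^{-C-3}$ is almost surely integrable over this half-plane. The mean value property then gives the bound in (ii) for $\im z\geq1$. By (\ref{product}), for fixed $\re z$ the modulus of $\Lambda(z)e^{-i\pi z}$ is a non-decreasing function of $|\im z|$, so the bound holds everywhere. The assertion on the spectrum is the Paley--Wiener--Schwartz theorem.

For $z=t+iy$ with $y>0$, formula (\ref{product}) shows that one argument of $\Lambda(z+c)/\Lambda(z)$ is
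\[
\im\int_z^{z+c}\frac{\Lambda'(w)}{\Lambda(w)}\,dw=\pi c-\sum_{x\in X}\int_{t-x}^{t-x+c}\frac{y\,ds}{s^2+y^2}.
\]
Because $X$ is $c$-separated, the intervals of integration have disjoint interiors. The sum therefore lies in $[0,\pi]$, and $f(z)$ has an argument in $[-\frac\pi2,\frac\pi2]$. Finally, $f(z)$ is the limit of $\omega R_\delta(z)/R_\delta(z+c)$, and this gives $S_tf(z)=f(z+t)$.
\end{proof}

\section{Factorization at the critical separation}\label{critical}

The function $1/\Lambda$ satisfies $f(z)/\Lambda(z+c)=\omega/\Lambda(z)$. We now show that the truncated reciprocal
\[
W_\delta=PR_\delta(i\delta)
\]
satisfies the same equation up to an error of bounded norm, although $\|W_\delta\|^2$ is of order $1/\delta$. The mechanism is the one by which a maximal vector determines an extremal function in Sarason \cite{Sar}: when a compressed contraction preserves the norm of a vector, the compression discards nothing.

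\begin{lemma}\label{key}
Write $f=f(i\delta)$ and
\[
\Delta_\delta=\frac{f\,S_cW_\delta-\omega W_\delta}{f+1}.
\]
Then $\|\Delta_\delta\|=O(1)$ as $\delta\to0$.
\end{lemma}

\begin{proof}
Put $z=i\delta$. The variables $f_\eta=\omega R_\eta(z)/R_\eta(z+c)$ tend to $f$ almost surely as $\eta\to0$. For fixed $\delta$ they are bounded in $L^4(\p)$ by Lemma \ref{moments}, so they converge in $L^2(\p)$. Let $R=R_\delta(z+c)$, which is bounded, and put
\[
U=PR=S_cW_\delta,\qquad V=P(fR),\qquad\varphi=\frac{f-1}{f+1}.
\]
By Lemma \ref{entire}(iii) we have $|\varphi|\leq1$, and the paths of $\varphi$ extend to bounded holomorphic functions in the upper half-plane. Hence $\varphi$ has spectrum in $[0,\infty)$, and by (S2) multiplication by $\varphi$ preserves the kernel of $P$. Applying $P$ to the identity $\varphi\,(f+1)R=(f-1)R$ therefore gives
\[
P\big(\varphi\,(V+U)\big)=V-U.
\]
By Pythagoras' theorem,
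\[
\|\varphi\,(V+U)-(V-U)\|^2=\|\varphi\,(V+U)\|^2-\|V-U\|^2\leq4\re\langle V,U\rangle .
\]
The variable on the left is $2(fU-V)/(f+1)$. Since $|f+1|\geq1$, we obtain
\begin{equation}\label{two}
\|\Delta_\delta\|\leq(\re\langle V,U\rangle)^{1/2}+\|V-\omega W_\delta\|.
\end{equation}

To estimate the right-hand side, note that $W_\delta=Pe^{Z_w}$, $U=Pe^{Z_u}$ and $V=\omega\lim_{\eta\to0}Pe^{Z_{v_\eta}}$, where
\[
w=e^{-2\pi\delta\xi}\psi_\delta,\qquad u=e(c\xi)w,\qquad
v_\eta=w+e^{-2\pi\delta\xi}(\psi_\eta-\psi_\delta)(1-e(c\xi)).
\]
We have $|w-\psi_\delta|\leq2\pi\delta\xi$ for $\xi>0$, and $|v_\eta-w|\leq2\pi\xi\mathbf 1_{(0,2\delta]}$ for $\eta\leq\delta$. So Lemma \ref{inner} applies to every pair of these symbols, uniformly in $\eta$.

First, each of the four inner products formed from $V$ and $\omega W_\delta$ equals $\kappa\theta/\delta+O(1)$. Hence $\|V-\omega W_\delta\|^2=O(1)$. Secondly,
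\[
\langle V,U\rangle=\frac{\kappa\omega}\delta\int_0^\theta e(-cs)\,ds+O(1)
=\frac\kappa\delta\,\frac{\sin\pi c\theta}{\pi c}\,e^{i\pi(1/2-c-c\theta)}+O(1).
\]
Since $c+c\theta=1$, the main term is purely imaginary. Both terms in (\ref{two}) are therefore bounded.
\end{proof}

A bounded error is negligible where $R_\delta$ is large. Lemma \ref{large} says that such configurations can be found inside any invariant event of positive probability. This leads to our main result on point processes.

\begin{theorem}\label{rigid}
Let $0<\theta\leq1$ and $c=1/(1+\theta)$. If a stationary point process $X$ is mock-Gaussian up to $\theta$ and $c$-separated, then almost surely $X$ is contained in a translate of $c\Z$.
\end{theorem}

\begin{proof}
Let $\Omega_0$ be the invariant event that some two points of $X$ differ by a number outside $c\Z$. Suppose that $\p(\Omega_0)>0$.

\smallskip
\emph{The complementary factor.} The spectrum of $W_\delta$ lies in $[0,\theta]$. By (S1) and the Paley--Wiener--Schwartz theorem there is almost surely an entire function $H_\delta$, with polynomial growth and spectrum in $[0,\theta]$ on each horizontal line, such that
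\[
H_\delta(t+i\delta)=S_tW_\delta\quad\text{for almost every }t.
\]
By the definition of $W_\delta$ and (S1), the function $R_\delta-H_\delta$ has spectrum in $[\theta,\infty)$ on the line $\im z=\delta$. The same holds on the line $\im z=1$, because moving to that line multiplies the Fourier transforms of both functions by $e^{-2\pi(1-\delta)\xi}$. Define
\[
G_\delta(z)=\frac{\Lambda(z)H_\delta(z)}{R_\delta(i)}.
\]
This function vanishes on $X$, and its spectrum lies in $[0,1+\theta]=[0,1/c]$. Translate the definition of $\Delta_\delta$ by $t$ and clear the denominator. With $z=t+i\delta$, we find that for almost every $t$
\begin{equation}\label{period}
G_\delta(z+c)-G_\delta(z)=\frac{\Lambda(z+c)+\bar\omega\Lambda(z)}{R_\delta(i)}\,S_t\Delta_\delta .
\end{equation}

\smallskip
\emph{Choice of a configuration.} By Lemmas \ref{moments} and \ref{key}, if $C_0$ is large enough then
\[
\rho_\delta=\int_\R\frac{|S_t\Delta_\delta|}{1+t^2}\,dt+\int_\R\Big|\frac{R_\delta(t+i)}{R_\delta(i)}\Big|\frac{dt}{(2+|t|)^{C_0}}
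\]
has bounded expectation. Let $p_0$ be as in Lemma \ref{large}, and choose $C_2$ so that $\p(\rho_\delta>C_2)\leq p_0/2$. For all small $\delta$ the event
\[
\Omega_0\cap\big\{\log|R_\delta(i)|\geq p_0\sqrt{\log(1/\delta)}\big\}\cap\{\rho_\delta\leq C_2\}
\]
has probability at least $p_0/2$. With positive probability infinitely many of these events occur. We may therefore fix a configuration in $\Omega_0$, for which all the preceding almost sure statements hold, and a sequence $\delta\to0$ along which
\begin{equation}\label{good}
|R_\delta(i)|\to\infty\qquad\text{and}\qquad\rho_\delta\leq C_2 .
\end{equation}
The rest of the argument is deterministic.

\smallskip
\emph{The lattice.} Take $x,x'\in X$ with $x-x'\notin c\Z$, and put
\[
h(\xi)=e\big((\xi-1/c)x\big)-e\big((\xi-1/c)x'\big).
\]
Then $h(1/c)=0$ and $h(0)\neq0$. Write $\widehat G_\delta[\,\cdot\,]$ for the action of the compactly supported distribution $\widehat G_\delta$, so that $G_\delta(z)=\widehat G_\delta[e(z\,\cdot)]$. Choose smooth functions $\chi_0$ and $\chi_1$, compactly supported in $(-\infty,\theta)$ and $(0,2/c)$ respectively, whose sum is $1$ on a neighbourhood of $[0,1/c]$. Note that $\chi_0(0)=1$. As $G_\delta(x)=G_\delta(x')=0$,
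\begin{equation}\label{split}
0=\widehat G_\delta[h]=\widehat G_\delta[\chi_0h]+\widehat G_\delta[\chi_1h].
\end{equation}

The only zero of $e(c\xi)-1$ in $(0,2/c)$ is a simple one at $1/c$, where $h$ vanishes. Thus $\chi_1h=(e(c\xi)-1)b(\xi)$ for a smooth, compactly supported $b$. Define $k_\delta$ by $\int k_\delta(t)e(\xi t)dt=e^{2\pi\delta\xi}b(\xi)$. The functions $k_\delta$ form a bounded set in the Schwartz space, and
\[
\widehat G_\delta[\chi_1h]=\int_\R k_\delta(t)\big(G_\delta(t+c+i\delta)-G_\delta(t+i\delta)\big)dt.
\]
By (\ref{period}) and Lemma \ref{entire}(ii), this has modulus at most $C_X\rho_\delta/|R_\delta(i)|$. By (\ref{good}) it tends to zero.

Next define the Schwartz function $k$ by $\int k(t)e(\xi t)dt=e^{2\pi\xi}\chi_0(\xi)h(\xi)$, so that $\widehat G_\delta[\chi_0h]=\int k(t)G_\delta(t+i)dt$. On the line $\im z=1$ the function $\Lambda\cdot(R_\delta-H_\delta)$ has polynomial growth and spectrum in $[\theta,\infty)$, so its integral against $k$ is zero. Hence
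\[
\widehat G_\delta[\chi_0h]=\int_\R k(t)\,\Lambda(t+i)\frac{R_\delta(t+i)}{R_\delta(i)}\,dt.
\]
By Lemma \ref{entire} the factor multiplying $k(t)$ tends to $1$ locally uniformly. The tails of the integral are uniformly small, because $k$ decreases rapidly, $\Lambda$ has polynomial growth and $\rho_\delta\leq C_2$. The integral therefore tends to $\int k(t)dt=h(0)$.

Passing to the limit in (\ref{split}) gives $h(0)=0$, a contradiction.
\end{proof}

\section{Consequences for the zeros}\label{consequences}

We now return to the zeta function. Recall Montgomery's function \cite{Mon},
\[
F(\alpha,T)=\frac1{L_T}\sum_{k,l\leq N(T)}T^{i\alpha(\gamma_k-\gamma_l)}\frac4{4+(\gamma_k-\gamma_l)^2},
\]
which is non-negative. Let $\Gamma$ be the $2$-periodic measure on $\R$ whose restriction to $(-1,1]$ is a unit mass at the origin plus $|\alpha|\,d\alpha$. The substance of the next theorem is part (i). The values in (ii) and (iii) are those known to go with the Alternative Hypothesis \cite{FGL,Bal,LR1}, and we include their short derivation.

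\begin{theorem}\label{zeta}
Assume RH, and suppose that (\ref{noshort}) holds along some sequence $T\to\infty$. Then along the same sequence:
\begin{enumerate}
\item[(i)] the Alternative Hypothesis (\ref{AH}) holds;
\item[(ii)] $F(\alpha,T)\,d\alpha$ converges vaguely to $\Gamma$;
\item[(iii)] $\nu_T([\frac12-\varepsilon,\frac12+\varepsilon])\to\frac12-\frac2{\pi^2}$ for every $\varepsilon\in(0,\frac12)$.
\end{enumerate}
In particular, (\ref{noshort}) and (\ref{AH}) are equivalent under RH.
\end{theorem}

\begin{proof}
It is enough to prove (i)--(iii) along any subsequence on which $X_T$ converges to a process $X$ as in Lemma \ref{limit}. For $T/\log T\leq\gamma_k\leq T$, which excludes only $o(N(T))$ indices, we have $x_{k+1}-x_k=(1+o(1))d_k$ uniformly. We may therefore work with the gaps $x_{k+1}-x_k$.

Let $I$ be an open interval of length less than $\frac12$. The probability that $X_T$ has at least two points in $I$ is at most
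\[
\frac{|I|}{L_T}\,\#\{k<N(T):x_{k+1}-x_k<|I|\},
\]
and this tends to zero by (\ref{noshort}). Having at least two points in $I$ is an open condition in the vague topology, so $X$ almost surely has at most one. Using intervals with rational endpoints, we see that $X$ is $\frac12$-separated. Theorem \ref{rigid} with $\theta=1$ shows that all differences of points of $X$ lie in $\frac12\Z$.

Apply (\ref{corr}) with $n=1$ and non-negative, compactly supported $h$ vanishing on $\frac12\Z\setminus\{0\}$. For every $A$, this shows that only $o(N(T))$ gaps are at most $A$ and at distance more than $\varepsilon$ from $\{\frac12,1,\frac32,\ldots\}$. At most $L_T/A+1$ gaps exceed $A$. Letting $A\to\infty$ proves (i).

For $j\in\Z$ let $p_j$ be the expected number of $y\in X\cap[0,1)$ for which $y+j/2\in X$, so that $p_0=1$. The measure $\sum_jp_j\delta_{j/2}$ is positive definite. Its Fourier transform is a positive $2$-periodic measure $\Gamma'$, and
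\[
\E|X(g)|^2=\int|\hat g|^2d\Gamma',\qquad p_j=\frac12\int_{(-1,1]}e(j\alpha/2)\,\Gamma'(d\alpha).
\]
By (\ref{mock}) with $n=2$, we have $\Gamma'=\Gamma$ on $(-1,1)$. The equation $p_0=1$ then forces $\Gamma'(\{1\})=0$. Hence $\Gamma'=\Gamma$, and
\[
p_1=\frac12\Big(1+\int_{-1}^1|\alpha|\cos\pi\alpha\,d\alpha\Big)=\frac12-\frac2{\pi^2}.
\]
The weight in the definition of $F$ is bounded and tends to $1$ uniformly for bounded $x_k-x_l$. So for smooth, compactly supported $r$, (\ref{corr}) gives
\[
\int F(\alpha,T)r(\alpha)\,d\alpha\to\sum_jp_j\hat r(j/2)=\int r\,d\Gamma.
\]
Since $F\geq0$, this proves (ii).

By (\ref{corr}) again, there are $(p_1+o(1))N(T)$ pairs $k<l$ with $|x_l-x_k-\frac12|\leq\varepsilon$. Such a pair with $l>k+1$ gives three zeros in an interval of length $\frac12+\varepsilon<1$. The process $X$ has no three points in an interval of length less than $1$, so by (\ref{corr}) with $n=2$ there are only $o(N(T))$ pairs of this kind. This proves (iii). Finally, (\ref{AH}) trivially implies (\ref{noshort}).
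\end{proof}

\begin{corollary}\label{half}
Assume RH. For every $\varepsilon>0$,
\[
\liminf_{T\to\infty}\nu_T([0,\tfrac12+\varepsilon])>0.
\]
That is, $\mu_D\leq\frac12$. Moreover, either $\mu<\frac12$ or the Alternative Hypothesis (\ref{AH}) is true.
\end{corollary}

\begin{proof}
If $\nu_T([0,\frac12+\varepsilon])\to0$ along a sequence, then (\ref{noshort}) holds along it, and Theorem \ref{zeta}(iii) gives a contradiction. If $\mu\geq\frac12$, then (\ref{noshort}) holds as $T\to\infty$, and hence so does (\ref{AH}).
\end{proof}

Montgomery conjectured that $F(\alpha,T)\to1$ locally uniformly for $\alpha\geq1$. Our last result shows that an arbitrarily short piece of this conjecture is enough to pass the barrier, and that a one-sided bound will do.

\begin{corollary}\label{beyond}
Assume RH, and suppose that for some $\eta\in(0,1)$ either
\[
\liminf_{T\to\infty}\int_1^{1+\eta}F(\alpha,T)\,d\alpha>\eta-\frac{\eta^2}2
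\quad\text{or}\quad
\limsup_{T\to\infty}\int_{2-\eta}^{2+\eta}F(\alpha,T)\,d\alpha<1+\eta^2.
\]
Then $\mu_D<\frac12$.
\end{corollary}

\begin{proof}
If $\mu_D\geq\frac12$, we can choose $T_j\to\infty$ with $\nu_{T_j}([0,\frac12-\frac1j])<\frac1j$. Then (\ref{noshort}) holds along this sequence. By Theorem \ref{zeta}(ii) the two integrals converge along it to $\Gamma([1,1+\eta])=\eta-\eta^2/2$ and $\Gamma([2-\eta,2+\eta])=1+\eta^2$, which contradicts either hypothesis.
\end{proof}

We end with some remarks on the scope of these results.

\begin{enumerate}
\item Processes satisfying (\ref{standing}) exist. For $\theta=1$ the randomly translated discrete sine process on $\frac12\Z$ is one \cite{LR1}, and for smaller $\theta$ one may use the discrete sine process on $c\Z$ studied in \cite{LR2}. Hence the constant $\frac12$ in Corollary \ref{half} cannot be lowered by an argument that uses only Theorem \ref{RSthm}. We neither disprove the Alternative Hypothesis nor prove that $\mu<\frac12$.

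\item Because Theorem \ref{zeta} holds along arbitrary sequences, it has a stable form. For each $\eta>0$ there is $\varepsilon>0$ such that, for all large $T$, the inequality $\nu_T([0,\frac12-\varepsilon])<\varepsilon$ forces all but a proportion $\eta$ of the gaps up to height $T$ to lie within $\eta$ of $\{\frac12,1,\frac32,\ldots\}$. The proof goes through a compactness argument, and gives no explicit value for $\varepsilon$ or for the proportions in the two corollaries.

\item In \cite{LR1} the Alternative Hypothesis is stated for all sufficiently large indices. Correlations do not detect sets of zeros of density zero, and our conclusion (\ref{AH}) is correspondingly about almost all indices.
\end{enumerate}

\end{document}
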